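# On the Brunet–Derrida correction in a white noise environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** Demographic noise of strength $N^{-1/2}$ slows a Fisher–KPP front down by an amount of order $(\log N)^{-2}$. This law was predicted by Brunet and Derrida and proved by Mueller, Mytnik and Quastel. We show that it fails when the growth rate is perturbed by space-time white noise of any fixed strength $\beta>0$ for which the linearized equation still grows. The slowdown is then $(\frac34\beta^2+o(1))/\log N$. The result holds for every weak solution. The proof applies the regularization behind the mild Itô formula with a random evolution family, and it identifies the constant through the directed landscape.

**Contents.** 1 Introduction. 2 The linear equation in a strip. 3 Mild stochastic calculus in a random environment. 4 The speed of the front.

## 1 Introduction

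The equation
$$\partial_tu=\tfrac12\partial_x^2u+ru-u^2+\beta u\,\xi+N^{-1/2}\sqrt u\;\xi' \tag{1}$$
describes a population that invades the real line. Here $\xi$ and $\xi'$ are independent space-time white noises. The first is a fluctuating environment. The second is the demographic noise of a population with about $N$ individuals per unit length. The front is $R(t)=\sup\{x:u(t,x)>0\}$.

For $\beta=0$, Brunet and Derrida [6] predicted the front speed
$$c-\frac{\pi^2c}{2(\log N)^2}\,(1+o(1)),\qquad c=\sqrt{2r}. \tag{2}$$
Mueller, Mytnik and Quastel [20] proved this law for Wright–Fisher noise and a class of related coefficients. For particle systems see Bérard and Gouéré [4], and for recent work on pushed fronts see Etheridge et al. [15]. These results assume a constant environment. For environmental noise alone, Tripathy et al. [26] argued that the leading edge of the front obeys the KPZ equation; see also the survey [23]. Equations with both noises arise as scaling limits of population models [5, 22]. Whether (2) survives environmental noise appears to have been open.

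We show that it does not. Let $r>\beta^4/24$. By Theorem 4.4 in Subsection 4.3, almost surely every limit point of $R(t)/t$ is of the form
$$c-\frac{3\beta^2}{4\log N}\,(1+o(1)),\qquad c=\sqrt{2r-\beta^4/12}, \tag{3}$$
with deterministic bounds on the $o(1)$ as $N\to\infty$. Thus the order of the correction changes, and its coefficient no longer depends on $r$. We know of no earlier proof or prediction of (3). The theorem also covers other reaction terms and Wright–Fisher noise. It does not assert that $R(t)/t$ converges for fixed $N$.

As in [6], the guiding picture is that the equation is linear where $1/N\ll u\ll1$. This region is a moving strip of width $L=c^{-1}\log N$. For $\beta=0$, confinement to the strip lowers the growth rate by $\pi^2/(2L^2)$. Section 2 shows that for $\beta>0$ it lowers the growth rate by $3\beta^2/(4L)$ to leading order. Such $1/L$ corrections are familiar in KPZ growth [18]; compare also the formulas for the open KPZ equation in [2], which we do not use.

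To pass from (1) to the linear equation we use the idea behind the mild Itô formula of Da Prato et al. [9] and Cox et al. [8]: a mild solution $X$ with evolution family $S$ becomes an Itô process when $X_s$ is replaced by $S_{s,t}X_s$. In Proposition 3.1 we take for $S$ the random propagator of the environment. In Proposition 3.3 we apply the mild Itô formula forward to $u$ and backward to a dual process. This gives a decoupling inequality that replaces both uniqueness and the comparison principle. The duality builds on Horridge and Tribe [16] and Mytnik [22]. The use of oriented percolation follows Mueller and Tribe [21].

### 1.1 Notation

Let $p_t$ and $P_t$ be the heat kernel and semigroup of $\frac12\partial_x^2$. Their Dirichlet versions on a compact interval $I$ are $p^I_t$ and $P^I_t$. We write $u_t=u(t,\cdot)$, $\langle\phi,\psi\rangle=\int\phi\psi\,dx$, and $\|\cdot\|_q$ for the norm of $L^q(\mathbb P)$. The letter $C$ denotes constants that may change from line to line and do not depend on $N$ or on the width $\ell$ below.

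A *solution* of an SPDE is a nonnegative, continuous, adapted mild solution on some filtered probability space, with moments of all orders bounded uniformly in space on bounded time intervals. The noises are adapted, and their increments after time $t$ are jointly independent of $\mathcal F_t$. For the nonlinear equations below, solutions are obtained by the usual Lipschitz approximation; cf. [21, 24].

## 2 The linear equation in a strip

### 2.1 Preliminary results

Let $Z(s,x;t,y)$ be the Green function of $\partial_tZ=\frac12\partial_y^2Z+Z\xi$, and set
$$Y(s,x;t,y)=e^{(t-s)/24}Z(s,x;t,y),\qquad H(s,x;t,y)=\log\frac{Y(s,x;t,y)}{p_{t-s}(y-x)} .$$
Let $\mathcal L$ be the directed landscape [11]. The next two lemmas collect the known results that we need.

**Lemma 2.1** (The Green function).

(i) *$Z$ has a positive continuous version that satisfies the Chapman–Kolmogorov identity, and $Z(s,\cdot\,;t,\cdot)$ depends only on the noise in $[s,t]$. The law of $H$ is invariant under translations, time reversal and the shears $(t,x)\mapsto(t,x+\nu t)$. Moreover $\mathbb EZ=p_{t-s}(y-x)$, and $\|Z\|_q\le C_qp_{t-s}(y-x)$ for bounded $t-s$.*

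(ii) *For every $q\ge1$,*
$$\sup_{t\ge1}\Big\|\sup_{x,y\in[0,t^{2/3}]}t^{-1/3}|H(0,x;t,y)|\Big\|_q<\infty .$$

(iii) *As $T\to\infty$, the function $(2/T)^{1/3}\log Y(sT,2^{1/3}T^{2/3}x;tT,2^{1/3}T^{2/3}y)$ converges in law to $\mathcal L(x,s;y,t)$, locally uniformly on $\{s<t\}$.*

For (i) see [1], and for (iii) see Wu [27]. Item (ii) follows by Kolmogorov's criterion from the one-point tail bounds in [7, Section 2] and the $\frac12$-Hölder increment bound in [7, Theorem 1.3]. By time reversal the latter applies to both $x$ and $y$.

For a compact interval $I$ let $Z^I$ be the Dirichlet Green function, and put $Y^I=e^{(t-s)/24}Z^I$. The chaos expansion shows that $Z^I$ is the $L^2$ limit of the kernels obtained from $Z$ by killing outside $I$ along finer and finer time grids. Hence $0\le Z^I\le Z$, $\mathbb EZ^I=p^I$, and $Z^I$ satisfies the Chapman–Kolmogorov identity.

Next consider last passage percolation on $\mathbb Z^2$ with independent rate one exponential weights, omitting the first vertex of each path. For $k\in\mathbb N$ put $n=2^{5/3}k^{2/3}$ and identify $(x,t)$ with a lattice point nearest to $(kt+nx/2,\,kt-nx/2)$. Let $G_k(x,s;y,t)$ be the passage time minus $4k(t-s)$, divided by $2^{4/3}k^{1/3}$. Define $G_k^{[\varepsilon]}$ in the same way using only paths with $x\in[-\varepsilon,1+\varepsilon]$.

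**Lemma 2.2** (Last passage percolation).

(i) *$G_k\to\mathcal L$ in law, locally uniformly.*

(ii) *For fixed $t,\varepsilon>0$, the maxima of $|G_k(x,0;y,t)|$ and $|G^{[\varepsilon]}_k(x,0;y,t)|$ over $x,y\in[0,1]$ are bounded in $L^2$ as $k\to\infty$.*

(iii) *For large $k$, the geodesic from $(0,0)$ to $(0,\delta)$ leaves $[-\varepsilon,\varepsilon]$ with probability at most $C\exp(-\varepsilon\delta^{-2/3}/C)$.*

(iv) *For $\varepsilon\ge0$, the almost sure limit of $G^{[\varepsilon]}_k(0,0;0,t)/t$ as $t\to\infty$ tends to $-\frac3{4(1+2\varepsilon)}$ as $k\to\infty$.*

Item (i) is from [12], and (ii) and (iii) are from [3, Section 4 and Appendix C]. For (iv), last passage percolation on $j+1$ adjacent diagonals is the open TASEP on $j$ sites with all rates equal to one. Its stationary current is $\frac{j+2}{2(2j+1)}$ by [13]. The passage time per diagonal step is the reciprocal, $4-\frac6{j+2}$. Now take $j=(1+2\varepsilon)n+O(1)$ and note that $6k/(2^{4/3}k^{1/3}n)=\frac34$.

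### 2.2 Setting

In the rest of this section $\ell$ is large and
$$T=(\ell^3/2)^{1/2},\qquad \omega=T/\ell=(T/2)^{1/3},\qquad I_\varepsilon=\big[-(\tfrac12+\varepsilon)\ell,(\tfrac12+\varepsilon)\ell\big].$$
Thus $\ell=2^{1/3}T^{2/3}$ and $\ell^2=2\omega T$. Let $h\in[1,2)$ be such that $T/h$ is a power of two. A *dyadic interval* is an interval $[i2^{-j}T,(i+1)2^{-j}T]$ of length at least $h$. Put $\omega_\tau=\omega(\tau/T)^{1/4}$ and
$$M=1+\sup\frac{|H(s,x;t,y)|}{\omega_{t-s}\,(1+(|x|+|y|)/\ell)},$$
where the supremum runs over dyadic $[s,t]\subset[0,T]$ and $x,y\in\mathbb R$.

The letter $\delta$ denotes a negative power of two. Let $Y^\delta$ be the kernel obtained by composing $Y$ over time steps of length $\delta T$, with all intermediate points restricted to $I_0$. Similarly, for $m\in\mathbb N$ let
$$\mathcal L^\delta(x,0;y,m)=\max\sum_{i=1}^{m/\delta}\mathcal L\big(x_{i-1},(i-1)\delta;x_i,i\delta\big),$$
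where $x_0=x$, $x_{m/\delta}=y$, and the other $x_i$ range over $[0,1]$. Let $\overline\gamma_{\delta,m}$ and $\underline\gamma_{\delta,m}$ be the expected maximum and minimum of this quantity over $x,y\in[0,1]$.

**Lemma 2.3.** *In the setting of Subsection 2.2, every moment of $M$ is bounded uniformly in $\ell$. If $t/T$ stays in a compact subset of $(0,\infty)$, the same holds for $\sup_{x,y}|H(0,x;t,y)|/(\omega(1+(|x|+|y|)/\ell))$.*

*Proof of Lemma 2.3.* Fix a dyadic interval of length $\tau=2^{-j}T$ and tile the $(x,y)$-plane by squares of side $\tau^{2/3}$. By Lemma 2.1(i) and (ii), the supremum of $|H|/\omega_\tau$ on each square has $q$-th moment at most $C2^{-jq/12}$. For $q>2$ the weights $(1+(|x|+|y|)/\ell)^{-q}$ of the squares sum to at most $C2^{4j/3}$. There are $2^j$ intervals of this length, and $\sum_j2^{j(7/3-q/12)}<\infty$ for $q>28$. The second claim is the same computation for a single interval. ∎

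### 2.3 Walls at discrete times

**Lemma 2.4.** *The sequences $\overline\gamma_{\delta,m}/m$ and $\underline\gamma_{\delta,m}/m$ have a common limit $\gamma_\delta$ as $m\to\infty$, and $\gamma_\delta\to-\frac34$ as $\delta\to0$.*

*Proof of Lemma 2.4.* In $m$, the sequence $\overline\gamma_{\delta,m}$ is subadditive and $\underline\gamma_{\delta,m}$ is superadditive. The endpoints enter only the first and last summands of $\mathcal L^\delta$, so the difference of the two sequences is bounded in $m$. This proves the first claim.

For $k$ divisible by $1/\delta$, build $G^\delta_k$ from $G_k$ as $\mathcal L^\delta$ is built from $\mathcal L$. Let $\gamma_{\delta,k}=\lim_mG_k^\delta(0,0;0,m)/m$. By super- and subadditivity, $m\gamma_{\delta,k}$ lies between the expected minimum and maximum of $G^\delta_k(x,0;y,m)$ over $x,y\in[0,1]$. Lemma 2.2(i) and (ii) therefore give $\gamma_{\delta,k}\to\gamma_\delta$. Since $G_k^{[0]}\le G_k^\delta$, Lemma 2.2(iv) gives $\gamma_\delta\ge-\frac34$.

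For the converse fix $\varepsilon>0$ and set
$$D_k=\max_{x,y\in[0,1]}\big(G_k^\delta(x,0;y,1)-G_k^{[\varepsilon]}(x,0;y,1)\big)_+ .$$
Since $G_k^\delta\le G_k$, these variables are bounded in $L^2$, with a bound independent of $\delta$. Suppose that on each of the $1/\delta$ time steps the geodesics from $0$ to $0$ and from $1$ to $1$ stay within $\varepsilon$ of their endpoints. By planarity, all geodesics between points of $[0,1]$ over these steps then stay in $[-\varepsilon,1+\varepsilon]$, so $D_k=0$. Lemma 2.2(iii) now gives $\lim_{\delta\to0}\limsup_k\mathbb ED_k=0$.

Finally, $\gamma_{\delta,k}$ exceeds the growth rate of $G_k^{[\varepsilon]}$ by at most $\mathbb ED_k$. Hence $\limsup_{\delta\to0}\gamma_\delta\le-\frac3{4(1+2\varepsilon)}$ for every $\varepsilon>0$. ∎

**Proposition 2.5.** *In the setting of Subsection 2.2, let $\eta>0$. For every sufficiently small $\delta$ there is $m$ such that the variables*
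$$\Xi=\log\sup_{x\in I_0}\int_{I_0}Y^\delta(0,x;mT,y)\,dy,\qquad \Xi'=\log\inf_{x,y\in I_0}Y^\delta(0,x;mT,y)$$
*have the following properties for large $\ell$:*

(i) $\mathbb E\max\{\Xi,-\ell^{3/5}\}\le-(\frac34-\eta)m\omega$;

(ii) *$\mathbb E\,\Xi'\ge-(\frac34+\eta)m\omega$ and $\|\Xi'\|_2\le C\omega$.*

*Proof of Proposition 2.5.* Fix $\delta$ and $m$. By Lemma 2.1(iii) and Laplace's method on the compact range of integration, $\Xi/\omega$ and $\Xi'/\omega$ converge in law to the maximum and minimum of $\mathcal L^\delta$. Their moments are bounded by Lemma 2.3. Since $\ell^{3/5}/\omega\to\infty$, the two expectations divided by $\omega$ converge to $\overline\gamma_{\delta,m}$ and $\underline\gamma_{\delta,m}$. Apply Lemma 2.4. ∎

### 2.4 Absorbing walls

The next lemma confines the polymer by dyadic chaining, as in [10, 11].

**Lemma 2.6.** *In the setting of Subsection 2.2, let $\varepsilon\in(0,\frac1{10}]$. Let $\hat Y$ be obtained by composing $Y$ over steps of length $h$, with intermediate points in $I_{\varepsilon/2}$. There is $C_\varepsilon$ such that for every $\delta$, all large $\ell$ and all $x,y\in I_0$,*
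$$\hat Y(0,x;T,y)\ge2^{-1/\delta}\exp\big(-C_\varepsilon\,\omega M^2\,\mathbf 1_{\{C_\varepsilon M>1/\delta\}}\big)\,Y^\delta(0,x;T,y).$$

*Proof of Lemma 2.6.* Call a dyadic interval of length $\tau$ *short* if $M\tau/T\le c_1\varepsilon^2$, where $c_1$ is a small absolute constant. We first show that $\hat Y\ge\frac12Y$ on short intervals when both endpoints lie in $I_0$.

Write $Y$ as an integral over the positions at multiples of $h$, and normalize the integrand to a probability measure. Reveal the positions by repeated bisection. Consider a short interval of length $\tau\ge2h$ whose endpoint positions are known and lie in $I_{\varepsilon/2}$. Let $z$ be the displacement of the midpoint position from their average. Its conditional density is at most
$$p_{\tau/4}(z)\exp\big(CM\omega_\tau(1+|z|/\ell)\big).$$
We have $M\tau\omega_\tau=\frac12M\ell^2(\tau/T)^{5/4}\le\ell^2$. By the Cauchy–Schwarz inequality, for a large absolute constant $A$, the event $|z|>A\sqrt{M\tau\omega_\tau}$ has conditional probability at most
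$$2\exp\big((C+C^2-A^2)M\omega_\tau\big)\le2e^{-\omega_h}.$$
Summed over the levels of bisection, these thresholds are at most $3A\ell\sqrt{c_1}\,\varepsilon$. This is at most $\varepsilon\ell/2$ for small $c_1$. So the path stays in $I_{\varepsilon/2}$ unless a threshold is exceeded. There are at most $T$ midpoints and $2Te^{-\omega_h}\le\frac12$, which proves the claim.

If the intervals of length $\delta T$ are short, the claim gives the lemma. Otherwise let $\tau$ be the largest short length, or $\tau=h$ if there is none. Then $T/\tau\le C_\varepsilon M$. At the multiples of $\tau$, restrict the path to unit subintervals of $I_0$ that meet the straight line from $x$ to $y$. Each step with displacement $\Delta$ contributes at least $\frac12p_\tau(\Delta)e^{-CM\omega}$, and $\sum\Delta^2/\tau\le C(\omega+T/\tau)$. Thus $\hat Y\ge e^{-C_\varepsilon M^2\omega}$. On the other hand $Y^\delta\le Y\le e^{CM\omega}$, and the lemma follows. ∎

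**Proposition 2.7.** *In the setting of Subsection 2.2, let $\eta>0$, $\varepsilon\in(0,\frac1{10}]$, $\alpha\in(0,\varepsilon^2]$ and $I=I_\varepsilon$. There are times $t_*\sim\alpha\ell^2$ and $\xi$-measurable events $G$ with $\mathbb P(G)\to1$ such that:*

(i) *uniformly over probability densities $\phi,\mu$ on $I_0$, with probability tending to one,*
$$\iint\phi(x)\,Y^I(0,x;t_*,y)\,\mu(y)\,dx\,dy\ge e^{-(3/4+\eta)t_*/\ell};$$

(ii) *with an absolute constant $C$, for $0\le s<t\le t_*$ and $x,y\in I$,*
$$\|\mathbf 1_G\,Y^I(s,x;t,y)\|_4\le Ce^{C\alpha\ell}\big(1+p_{t-s}(y-x)\big).$$

*Proof of Proposition 2.7.* Let $M_i$ be the copy of $M$ for the block $[(i-1)T,iT]$. These copies are independent. Choose $\delta$ and $m$ so that Proposition 2.5 holds with $\eta/3$ and, by Lemma 2.3, so that $C_\varepsilon\mathbb E[M^2;C_\varepsilon M>1/\delta]\le\eta/3$. Let $t_*$ be the largest multiple of $mT$ below $\alpha\ell^2$. Then $t_*/T\to\infty$.

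Apply Lemma 2.6 on each block and Proposition 2.5(ii) on each group of $m$ blocks. By Chebyshev's inequality and $\omega/T=1/\ell$, with probability tending to one,
$$\inf_{x,y\in I_0}\hat Y(0,x;t_*,y)\ge2e^{-(3/4+\eta)t_*/\ell}.$$
Now replace each one-step kernel in $\hat Y$ by its Dirichlet version. The resulting kernel is bounded by both $\hat Y$ and $Y^I$. For $x,y\in I_{\varepsilon/2}$, the Brownian bridge crossing formula gives $p_h-p_h^I\le2e^{-\varepsilon^2\ell^2/4}p_h$. The replacement therefore lowers the expectation by at most
$$2t_*\,e^{t_*/24}e^{-\varepsilon^2\ell^2/4}\le e^{-\varepsilon^2\ell^2/5}.$$
Markov's inequality proves (i).

Let $G=\{\sum_{i\le t_*/T}M_i\le Ct_*/T\}$ with $C$ large. If $s'<t'$ are multiples of $h$, split $[s',t']$ into whole blocks and dyadic subintervals of the first and last block, using each length at most twice in each of these two blocks. On $G$ this gives
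$$Y^I(s',\cdot\,;t',\cdot)\le\exp\Big(C\omega\sum_iM_i\Big)\le e^{C\alpha\ell}.$$
For $t-s\le6$, item (ii) follows from Lemma 2.1(i). Otherwise apply Chapman–Kolmogorov at the first and last multiples of $h$ in $(s,t)$, and use Lemma 2.1(i) on the two end pieces. ∎

## 3 Mild stochastic calculus in a random environment

### 3.1 Setting

We normalize $\beta=1$ until Subsection 4.3. Let $r>\frac1{24}$, $c=\sqrt{2r-1/12}$ and $\Lambda\ge1$. Let $f,g$ be continuous functions on $[0,\infty)$ with
$$ru-\Lambda u^2\le f(u)\le ru-u^2/\Lambda,\qquad u/\Lambda-\Lambda u^2\le g(u)^2\le\Lambda u . \tag{4}$$
Let $u_0\ge0$ be bounded and continuous, with $u_0(x)=0$ for large $x$ and $\liminf_{x\to-\infty}u_0(x)>0$. For $N>\Lambda$ let $L=c^{-1}\log N$, and let $u$ be a solution of
$$\partial_tu=\tfrac12\partial_x^2u+f(u)+u\,\xi+N^{-1/2}g(u)\,\xi' $$
with initial value $u_0$. Put $R(t)=\sup\{x:u(t,x)>0\}$ and $\mathcal G_t=\mathcal F_t\vee\sigma(\xi)$. The filtration $\mathcal G$ thus contains the whole future of the environment.

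### 3.2 Mild Itô processes with a random evolution family

**Proposition 3.1.** *Let $I$ be $\mathbb R$ or a compact interval with Dirichlet conditions, and let $\varrho\in\mathbb R$. Let $X,b,\sigma$ be predictable random fields whose second moments are bounded on bounded time intervals. Suppose that, in the mild sense on $I$,*
$$\partial_tX=\tfrac12\partial_x^2X+\varrho X+X\xi+b+\sigma\xi' .$$
*Put $S(s,x;t,y)=e^{\varrho(t-s)}Z^I(s,x;t,y)$, with $Z^{\mathbb R}=Z$, and $S_{s,t}\phi(y)=\int S(s,x;t,y)\phi(x)\,dx$. Then:*

(i) *$\xi'$ is a white noise for the filtration $\mathcal G$;*

(ii) *for $s<t$ and $y\in I$, almost surely,*
$$X_t(y)=S_{s,t}X_s(y)+\int_s^tS_{\tau,t}b_\tau(y)\,d\tau+\int_s^t\!\!\int_IS(\tau,x;t,y)\,\sigma_\tau(x)\,\xi'(d\tau\,dx),$$
*where the last term is an Itô integral for $\mathcal G$.*

*Proof of Proposition 3.1.* The $\sigma$-field $\mathcal F_s$, the increments of $\xi$ after $s$, and the increments of $\xi'$ after $s$ are mutually independent. This gives (i).

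The kernel $S(\tau,\cdot\,;t,\cdot)$ is $\mathcal F_t$-measurable and independent of $\mathcal F_\tau$. So the right side of (ii) is $\mathcal F_t$-measurable, and its last term has second moment
$$\int_s^t\!\!\int_I\mathbb ES(\tau,x;t,y)^2\;\mathbb E\sigma_\tau(x)^2\,dx\,d\tau\le C\int_s^t\!\!\int_I p_{t-\tau}(y-x)^2\,\mathbb E\sigma_\tau(x)^2\,dx\,d\tau. \tag{5}$$

We claim that the right side of (ii) solves the same mild equation as $X$ after time $s$. Insert the mild equation of $S$ into each of its three terms and exchange the order of integration. For the first two terms this is the stochastic Fubini theorem. For the third, first take $\sigma=\zeta\,\mathbf 1_{(s_1,s_2]}(\tau)\phi(x)$ with $\zeta$ bounded and $\mathcal F_{s_1}$-measurable. After expanding $S$ in Wiener chaos, both orders of integration give $\zeta$ times the same series of multiple Wiener integrals. The case of general $\sigma$ follows by approximation, using (5).

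The difference of the two sides of (ii) therefore solves the homogeneous equation with zero initial value and has bounded second moments. It vanishes by Gronwall's lemma. ∎

In particular, $s\mapsto S_{s,t}X_s(y)$ is an Itô process for $\mathcal G$. This is the regularization of [8, Section 3.2], now with a random evolution family.

### 3.3 Estimates for the density and the support

Item (iii) below uses the classical log-Laplace argument of [17, 25].

**Lemma 3.2.** *In the setting of Subsection 3.1, let $0\le s<t$. Then:*

(i) $\mathbb E[u_t(y)\mid\mathcal G_s]\le e^{r(t-s)}\int Z(s,x;t,y)\,u_s(x)\,dx$;

(ii) *$\mathbb E[u_t(y)\mid\mathcal F_s]\le\Lambda(r+1)$ if $t\ge s+1$;*

(iii) *for every $\mathcal F_s$-measurable $b$,*
$$\mathbb P\Big(\sup_{\tau\in[s+1,s+2]}R(\tau)>b\;\Big|\;\mathcal F_s\Big)\le CN\int e^{c(x-b)}u_s(x)\,dx .$$

*Proof of Lemma 3.2.* Item (i) follows from Proposition 3.1 and $f(u)\le ru$.

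For (ii), let $z(\tau)=\mathbb E[P_{t-\tau}u_\tau(y)\mid\mathcal F_s]$. The mild equation and Jensen's inequality give $z'\le rz-z^2/\Lambda$. Hence $z(t)\le\Lambda(r+1/(t-s))$.

For (iii) it suffices to treat deterministic $b$. Let $\chi\ge0$ be smooth with compact support in $(s+1,s+2)\times(b,\infty)$. Let $w\ge0$ solve
$$-\partial_\tau w=\tfrac12\partial_x^2w+rw-\frac{w^2}{2\Lambda N}+\chi,\qquad w_{s+2}=0 .$$
By (4) and $N>\Lambda$, the total noise variance $u^2+g(u)^2/N$ is at least $u/(\Lambda N)$. Itô's formula then shows that $\exp(-\langle u_\tau,w_\tau\rangle-\int_s^\tau\langle u,\chi\rangle)$ is a submartingale. Hence
$$\mathbb E\big[1-e^{-\int\langle u,\chi\rangle}\mid\mathcal F_s\big]\le\langle u_s,w_s\rangle .$$
For large $A$, the function $AN/(s+1-\tau)$ is a supersolution for $\tau\in[s,s+1)$. The function $ANe^{A(s+2-\tau)}\sinh^{-2}(c(x-b)/2)$ is a supersolution for $x<b$. Both blow up on the boundary of their regions. So $w_s(x)\le CNe^{c(x-b)}$, uniformly in $\chi$. Let $\chi$ increase to infinity on $(s+1,s+2)\times(b,\infty)$. ∎

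### 3.4 A mild duality inequality

**Proposition 3.3.** *In the setting of Subsection 3.1, let $\varepsilon\in(0,\frac1{10}]$, $\nu\in(0,c]$, $\varrho=r-\nu^2/2$ and $\theta=\Lambda N^{-\varepsilon}$. Let $I\subset[-(\frac12-\varepsilon)L,(\frac12-\varepsilon)L]$ be a compact interval, and let $\phi$ be a smooth probability density supported in its interior. Put*
$$U^a_t(x)=\sqrt N\,e^{\nu x}\,u(t,x+a+\nu t).$$
*Let $V$ be a solution on $I$, with Dirichlet conditions and its own independent noises, of*
$$\partial_tV=\tfrac12\partial_x^2V+\varrho V-\theta V^2+V\xi+\sqrt{2\theta V}\,\xi',\qquad V_0=\phi, \tag{6}$$
*and put $\Phi_t(\psi)=\mathbb Ee^{-\langle\psi,V_t\rangle}$. If $a_1,\dots,a_n$ have mutual distances at least $L$, then for $s,t\ge0$,*
$$\mathbb E\Big[\exp\Big(-\sum_j\langle U^{a_j}_{s+t},\phi\rangle\Big)\;\Big|\;\mathcal F_s\Big]\le\prod_j\Phi_t\big(U_s^{a_j}\big).$$

*Proof of Proposition 3.3.* On $I$ the factor $\sqrt Ne^{\nu x}$ lies in $[N^\varepsilon,N^{1-\varepsilon}]$. By (4), each $U=U^{a_j}$ therefore solves a heat equation on $I$ with drift at least $\varrho U-\theta U^2$ and noise variance at most $U^2+2\theta U$. The martingale parts for different $j$ are orthogonal, because the strips are disjoint.

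Take independent copies $V^j$ of $V$, independent of $u$ and its filtration. Write $\mathbf U_\tau=(U_\tau^{a_j})_j$ and $\mathbf V_\tau=(V^j_{s+t-\tau})_j$. Pairings of such families are summed over $j$. Define the symmetric functional
$$\Theta(\mathbf U,\mathbf V)=e^{-\langle\mathbf U,\mathbf V\rangle}\sum_j\int_I\Big(-\varrho U^jV^j+\theta(U^j)^2V^j+\theta U^j(V^j)^2+\tfrac12(U^jV^j)^2\Big)dx .$$
Fix an event in $\mathcal F_s$, and let $\mathbb E'$ denote expectation restricted to it.

Let $s\le s_1<s_2\le s+t$. Condition on $\mathbf V_{s_2}$ and apply Itô's formula to $\exp(-\langle\mathbf U_\tau,P^I_{s_2-\tau}\mathbf V_{s_2}\rangle)$. This is the mild Itô formula with evolution family $P^I$, except that $\mathbf U$ does not vanish on $\partial I$. Extend $P^I_{s_2-\tau}\mathbf V_{s_2}$ by zero. Applying $\partial_\tau+\frac12\partial_x^2$ to it gives nonnegative point masses on $\partial I$, of size $O((s_2-\tau)^{-1/2})$. Since $\mathbf U\ge0$, they add an increasing process to the pairing and can be dropped from an upper bound. Thus
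$$\mathbb E'e^{-\langle\mathbf U_{s_2},\mathbf V_{s_2}\rangle}\le\mathbb E'e^{-\langle\mathbf U_{s_1},P^I_{s_2-s_1}\mathbf V_{s_2}\rangle}+\int_{s_1}^{s_2}\mathbb E'\,\Theta(\mathbf U_\tau,P^I_{s_2-\tau}\mathbf V_{s_2})\,d\tau .$$
Next condition on $\mathbf U_{s_1}$ and apply the mild Itô formula to the $V^j$ in their own direction of time. This gives
$$\mathbb E'e^{-\langle\mathbf U_{s_1},\mathbf V_{s_1}\rangle}=\mathbb E'e^{-\langle P^I_{s_2-s_1}\mathbf U_{s_1},\mathbf V_{s_2}\rangle}+\int_{s_1}^{s_2}\mathbb E'\,\Theta(P^I_{\tau-s_1}\mathbf U_{s_1},\mathbf V_\tau)\,d\tau .$$
The first terms on the right agree because $P^I$ is symmetric.

Subtract, and sum over a partition of $[s,s+t]$. As the mesh tends to zero, continuity and the moment bounds show that both sums of integrals converge to $\int\mathbb E'\Theta(\mathbf U_\tau,\mathbf V_\tau)\,d\tau$. Hence
$$\mathbb E'e^{-\langle\mathbf U_{s+t},\mathbf V_{s+t}\rangle}\le\mathbb E'e^{-\langle\mathbf U_s,\mathbf V_s\rangle},$$
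and the independence of the $V^j$ gives the claim. ∎

## 4 The speed of the front

### 4.1 Upper bound

**Proposition 4.1.** *In the setting of Subsection 3.1, let $\eta,\varepsilon\in(0,\frac1{10}]$. For large $N$, almost surely,*
$$\limsup_{t\to\infty}\frac{R(t)}t\le c-\frac{3/4-3\eta}{(1+2\varepsilon)\log N}.$$

*Proof of Proposition 4.1.* Use Subsection 2.2 with $\ell=(1+2\varepsilon)L$, and take $\delta,m$ from Proposition 2.5. Put
$$X_t=\log\int e^{c(x-ct)}u_t(x)\,dx,\qquad\tau=1+mT,\qquad\Delta_k=\max\{X_{(k+1)\tau}-X_{k\tau},-\ell^{3/5}\}.$$
If $X_{k\tau}=-\infty$, then $u$ vanishes from then on, and we set $\Delta_k=-\ell^{3/5}$. By Lemma 3.2(i),
$$\mathbb E[e^{X_t}\mid\mathcal F_s]\le e^{X_s+(t-s)/24}. \tag{7}$$
In particular $\mathbb E[\Delta_k^2\mid\mathcal F_{k\tau}]\le CT^2$. The main task is to prove
$$\mathbb E[\Delta_k\mid\mathcal F_{k\tau}]\le-(\tfrac34-2\eta)m\omega. \tag{8}$$

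*Step 1: centering.* Condition on $\mathcal F_{k\tau}$ and relabel $k\tau$ as time $0$. Put $U_t(x)=e^{cx}u(t,x+x_0+ct)$, with $x_0$ chosen so that $\int U_0=1$. Then $\Delta_k=\max\{\log\int U_\tau,-\ell^{3/5}\}$. Since $r-c^2/2=\frac1{24}$, Lemma 3.2(i) and shear invariance give
$$\mathbb E[U_t(y)\mid\mathcal G_s]\le\int U_s(x)\,Y(s,x;t,y)\,dx, \tag{9}$$
where $Y$ is a copy of the kernel of Section 2. Let $J=[-\varepsilon L,(1+\varepsilon)L]$, $n=m/\delta$ and $t_i=1+i\delta T$ for $0\le i\le n$.

*Step 2: the mass outside $J$.* Consider the following events.

- $A_i$: $\int_{x<-\varepsilon L}e^{c|x|/2}\,U_{t_i}(x)\,dx\le N^{-\varepsilon/4}$.
- $B_i$: $U_{t_i}$ vanishes to the right of $J$.
- $E$: $\int Y(t_i,x;t,y)\,dy\le\exp(\ell^{3/5}(1+|x|/\ell))$ for all $x$, all $i<j\le n$ and $t\in\{t_j-1,t_j\}$.

Lemma 3.2(ii) gives $\mathbb EU_{t_i}(x)\le Ce^{cx}$, so $\mathbb P(A_i^c)\le CN^{-\varepsilon/4}$. If the supremum in the second part of Lemma 2.3 is at most $\ell^{1/25}$ for each of these time intervals, a Gaussian integral shows that $E$ holds. Hence $\mathbb P(E^c)\le CL^{-10}$. By (7), also $\int U_{t_0}\le L^{10}$ outside an event of probability $CL^{-10}$.

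Lemma 3.2(iii) gives
$$\mathbb P(B_j^c\mid\mathcal F_{t_j-1})\le CN^{-\varepsilon}\int U_{t_j-1}.$$
In particular $\mathbb P(B_0^c)\le CN^{-\varepsilon}$. On $E\cap A_0\cap B_0\cap\{\int U_{t_0}\le L^{10}\}$, inequality (9) gives $\mathbb E[\int U_{t_j-1}\mid\mathcal G_{t_0}]\le e^{3\ell^{3/5}}$ for $j\ge1$. So $\int U_{t_j-1}\le N^{\varepsilon/2}$ outside an event of probability $CL^{-10}$, and therefore $\mathbb P(B_j^c)\le CL^{-10}$.

*Step 3: the mass inside $J$.* Put $\Psi_n=1$ and
$$\Psi_i(x)=\int_JY(t_i,x;t_{i+1},y)\,\Psi_{i+1}(y)\,dy .$$
The variable $\Xi=\log\sup_J\Psi_0$ has the law described in Proposition 2.5. On $E\cap A_i\cap B_i$,
$$\langle U_{t_i},\Psi_i\rangle\le\langle U_{t_i},\mathbf 1_J\Psi_i\rangle+N^{-\varepsilon/5}.$$
By (9), the first term on the right has $\mathcal G_{t_{i-1}}$-conditional expectation at most $\langle U_{t_{i-1}},\Psi_{i-1}\rangle$. Iterating gives, on $E$,
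$$\mathbb E\Big[\mathbf 1_{\bigcap_i(A_i\cap B_i)}\int U_\tau\;\Big|\;\mathcal G_{t_0}\Big]\le e^{\Xi}\int U_{t_0}+(n+1)N^{-\varepsilon/5}.$$
By Markov's inequality, $\Delta_k\le\max\{\Xi,-\ell^{3/5}\}+C\log L$ outside an event of probability $CL^{-10}$. By the second moment bound, that event changes the expectation by $o(1)$. Proposition 2.5(i) now gives (8).

*Step 4: the front.* The strong law for martingale differences and (8) give
$$\limsup_{k\to\infty}X_{k\tau}/k\le-(\tfrac34-2\eta)m\omega .$$
By Lemma 3.2(iii) and (7), the probability that $R$ exceeds $ck\tau+X_{k\tau}/c+\sqrt k$ during $[k\tau+1,(k+1)\tau+1]$ is at most $C_Ne^{-c\sqrt k}$. Apply the Borel–Cantelli lemma, and note that
$$\frac{m\omega}{c\tau}=\frac{1+o(1)}{(1+2\varepsilon)\log N}. \qquad ∎$$

### 4.2 Lower bound

Fix $\eta\in(0,1]$. Choose $\varepsilon\in(0,\frac1{10}]$ with $(\frac34+\frac\eta4)/(1-4\varepsilon)\le\frac34+\frac\eta2$, and put
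$$\nu=c-\frac{3/4+\eta}{\log N},\qquad\ell=(1-4\varepsilon)L,\qquad I=I_\varepsilon .$$
Let $\phi$ be a smooth probability density supported in $(0,1)$. For large $N$ these choices are admissible in Proposition 3.3, and
$$\varrho-\tfrac1{24}=\tfrac12(c^2-\nu^2)=\big(\tfrac34+\eta+o(1)\big)/L .$$

**Lemma 4.2.** *With these choices there are $\kappa\in(0,\frac14]$ and times $t_*=t_*(N)$ such that the solution of (6) satisfies*
$$\sup_\mu\mathbb P\big(\langle\mu,V_{t_*}\rangle<N^{2\kappa}\big)\to0\qquad(N\to\infty),$$
*where $\mu$ ranges over the probability densities on $I_0$.*

*Proof of Lemma 4.2.* Apply Proposition 2.7 with $\eta/4$ and a small $\alpha$, and let $S=e^{(\varrho-1/24)(t-s)}Y^I$. With probability tending to one, uniformly in $\mu$,
$$\langle\mu,S_{0,t_*}\phi\rangle\ge e^{\eta t_*/(3L)}\ge N^{3\kappa},$$
where $\kappa=\min\{\frac14,\eta\alpha/(36c)\}$. Moreover
$$\|\mathbf 1_GS(s,x;t,y)\|_4\le C\Gamma\big(1+p_{t-s}(y-x)\big),\qquad\Gamma=e^{C\alpha L}. \tag{10}$$
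Fix $\alpha$ so small that $\Gamma^4\le N^{\varepsilon/2}$.

Put $v_t=S_{0,t}\phi$ and $\psi_s(x)=\int S(s,x;t_*,y)\mu(y)\,dy$. Proposition 3.1 gives
$$\langle\mu,V_{t_*}\rangle=\langle\mu,v_{t_*}\rangle-\theta\int_0^{t_*}\langle V_s^2,\psi_s\rangle\,ds+\int_0^{t_*}\!\!\int_I\psi_s\sqrt{2\theta V_s}\;\xi'(ds\,dx). \tag{11}$$
Since $V\ge0$ and the drift $-\theta V^2$ is nonpositive, the same proposition gives
$$\mathbb E[V_t(y)\mid\xi]\le v_t(y),\qquad\mathbb E[V_t(y)^2\mid\xi]\le2v_t(y)^2+4\theta\int_0^t\!\!\int_IS(s,x;t,y)^2\,v_s(x)\,dx\,ds .$$
By (10), we have $\|\mathbf 1_Gv_t(x)\|_4\le C\Gamma$ and $\|\mathbf 1_G\psi_s(x)\|_4\le C\Gamma(1+P_{t_*-s}\mu(x))$.

Now use Hölder's inequality and $\int p_s^2\le s^{-1/2}$. On $G$, the first moment of the second term in (11) and the second moment of the third are both at most $\theta L^C\Gamma^4$. This tends to zero, since $\theta=\Lambda N^{-\varepsilon}$. Thus $\langle\mu,V_{t_*}\rangle\ge N^{3\kappa}-1$ with probability tending to one. ∎

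**Proposition 4.3.** *In the setting of Subsection 3.1, for large $N$, almost surely $\liminf_{t\to\infty}R(t)/t\ge\nu$.*

*Proof of Proposition 4.3.* Call a site $(j,k)\in\mathbb Z\times\mathbb N_0$ *occupied* if
$$\langle U^{j\kappa L}_{kt_*},\phi\rangle\ge1 .$$
For large $N$, all sites $(j,0)$ with sufficiently negative $j$ are occupied. The *parents* of $(j,k+1)$ are $(j,k)$ and $(j-1,k)$. Call a site *closed* if it is unoccupied but has an occupied parent, and *open* otherwise.

*Step 1: a product bound.* Suppose that $(j,k+1)$ has an occupied parent, and let $a=j\kappa L$. Since $U^a(x)=e^{-\nu\kappa L}U^{a-\kappa L}(x+\kappa L)$, in either case
$$U^a_{kt_*}\ge N^{-\kappa}\|\phi\|_\infty^{-1}\,\mu$$
for some probability density $\mu$ on $[-\kappa L,1]\subset I_0$. By Lemma 4.2, $\Phi_{t_*}(U^a_{kt_*})\le\varepsilon_N$ for a deterministic sequence $\varepsilon_N\to0$.

Take $n$ sites in row $k+1$ whose positions have mutual distances at least $L$. Proposition 3.3 and Markov's inequality show that, given $\mathcal F_{kt_*}$, they are all closed with probability at most $(e\,\varepsilon_N)^n$. Every finite subset of a row contains such a separated subset of relative size at least $1/\lceil1/\kappa\rceil$. Conditioning row by row, we find $q_N\to0$ such that
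$$\mathbb P(\text{all sites of }A\text{ are closed})\le q_N^{|A|}\qquad\text{for every finite set }A .$$

*Step 2: percolation.* The contour argument for oriented percolation [14, Section 10] uses only this product bound. For small $q_N$ it shows that the probability of having no infinite open path from $n$ consecutive sites of row $0$ tends to zero as $n\to\infty$. So almost surely an infinite open path starts from an occupied site. By induction all of its sites are occupied, and its first coordinate is nondecreasing. Hence there is a random $j_*$ such that every row contains an occupied site with $j\ge j_*$.

*Step 3: intermediate times.* Let $\psi_b=1/\cosh(\cdot-b)$. Since $\psi_b''\le\psi_b$, the process $e^{-(r+1/2)t}\langle u_t,\psi_b\rangle$ is a continuous supermartingale. Put $b_k=\nu kt_*-2\sqrt k$, and let $\sigma_k$ be the first time after $kt_*$ at which $R\le b_k$.

For $x\le b_k\le b$ we have $\psi_b(x)\le2e^{b_k-b}\psi_{b_k}(x)$. Optional stopping, applied twice, and Lemma 3.2(ii) therefore give
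$$\mathbb E\big[\langle u_{(k+1)t_*},\psi_b\rangle;\ \sigma_k\le(k+1)t_*\big]\le C_Ne^{b_k-b}.$$
If $(j,k+1)$ is occupied and $b=j\kappa L+\nu(k+1)t_*$, then $\langle u_{(k+1)t_*},\psi_b\rangle\ge1/C_N$. Sum over the sites with $b\ge b_k+\sqrt k$. The probability that one of them is occupied while $\sigma_k\le(k+1)t_*$ is at most $C_Ne^{-\sqrt k}$.

By Step 2, such an occupied site exists for all large $k$. The Borel–Cantelli lemma gives $R>b_k$ on $[kt_*,(k+1)t_*]$ for all large $k$. ∎

### 4.3 The correction to the speed

**Theorem 4.4.** *Let $\beta>0$, $r>\beta^4/24$ and $c=\sqrt{2r-\beta^4/12}$. Let $f,g$ be continuous and satisfy (4) for some $\Lambda\ge1$. Let $u_0\ge0$ be bounded and continuous, with $u_0(x)=0$ for large $x$ and $\liminf_{x\to-\infty}u_0(x)>0$. For every $\eta>0$ there is $N_0$ such that, for $N\ge N_0$, every solution of*
$$\partial_tu=\tfrac12\partial_x^2u+f(u)+\beta u\,\xi+N^{-1/2}g(u)\,\xi',\qquad u(0,\cdot)=u_0,$$
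*satisfies almost surely*
$$c-\frac{(3/4+\eta)\beta^2}{\log N}\le\liminf_{t\to\infty}\frac{R(t)}t\le\limsup_{t\to\infty}\frac{R(t)}t\le c-\frac{(3/4-\eta)\beta^2}{\log N}.$$

*Proof of Theorem 4.4.* The function $u(\beta^{-4}t,\beta^{-2}x)$ solves the equation of Subsection 3.1 with $f/\beta^4$, $g/\beta$ and $r/\beta^4$ in place of $f$, $g$ and $r$. Condition (4) persists with another $\Lambda$, and all speeds are divided by $\beta^2$. Apply Propositions 4.1 and 4.3. ∎

Condition (4) holds for $f(u)=ru-u^2$ and $f(u)=ru(1-u)$, and for $g(u)=\sqrt u$ and $g(u)=\sqrt{u(1-u)_+}$. In particular, Theorem 4.4 proves (3) for equation (1).
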